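# Solving Random Linear Programs with Polylogarithmically Many Least Squares Fits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Interior point methods need few iterations in practice, but the iteration bounds proved for them grow polynomially with the dimension, even on random instances. We close this gap, up to logarithmic factors, for Todd's Gaussian model with $n$ variables, a proportional number of constraints and bounded planted feasible points. We write the centering step as repeated least squares regression of a pseudo-response with frozen weights. A step is then limited only by the largest relative change of a single slack. We prove that these changes have expected total $O(\log^3 n)$ along the central path. The resulting method needs no feasible starting point and finds the exact optimum in $O(\log^3 n)$ iterations on average. In particular, such programs can be solved in polylogarithmic expected parallel time.

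**Keywords:** Average-case analysis; central path; interior point method; linear programming; pseudo-response

## 1 Introduction

An interior point method solves a linear program (LP) in $n$ variables through a sequence of weighted least squares problems. The observed length of this sequence grows roughly like $\log n$ (Lustig et al., 1990), while the guarantees grow like $\sqrt n$. The question of proving a polylogarithmic bound for random instances goes back to Todd (1991) and Mizuno et al. (1993). It meets three obstacles.

1. The first is the Newton step. Its standard analysis requires the relative changes of the slacks to be small in Euclidean norm. This forces short steps even when each slack changes slowly.
2. The second is dependence. After one iteration, the weights are functions of the constraint matrix, and the weighted matrix no longer has independent entries.
3. The third is exact termination. Near the optimum, the weights spread over many orders of magnitude, and the analysis must remain valid there.

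Our goal is to overcome all three. Consider the primal and dual programs
$$\min\{\mathbf c^{\rm T}x: Ax=\mathbf b,\ x\ge0\},\qquad \max\{\mathbf b^{\rm T}y: s=\mathbf c-A^{\rm T}y\ge0\},\tag{1}$$
where $A\in\mathbb R^{m\times n}$ has columns $a_1,\dots,a_n$. In the model of Todd (1991), $A$ has independent standard normal entries and
$$\mathbf b=A\hat x,\qquad \mathbf c=\hat s+A^{\rm T}\hat y,\tag{2}$$
with $\hat x,\hat s$ chosen independently of $A$. The algorithm is not given $\hat x,\hat s$ or $\hat y$.

In the worst case, $O(\sqrt n)$ iterations are needed per bit of accuracy with the method of Renegar (1988), and Lee and Sidford (2014) replace $n$ by the rank up to logarithms. Constructions of Deza et al. (2008) and Allamigeon et al. (2018) force methods that follow the classical central path to take many steps. Cohen et al. (2019) make the iterations cheaper without reducing their number. Allamigeon et al. (2022) bound the iteration count through the geometry of the path, with a factor polynomial in $n$.

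For versions of Todd's model, Ye (1994) and Anstreicher et al. (1999) study exact termination. Their bounds have order $\sqrt n\log n$ for feasible methods and $n\log n$ for infeasible ones. Polynomial bounds are also known in the rotation-symmetric model (Huhn and Borgwardt, 2002) and in smoothed analysis (Spielman and Teng, 2003; Dunagan et al., 2011). These works control the accuracy at which one may stop, and keep the worst-case bound on the progress per step. Dedieu et al. (2005) use integral geometry to bound the average total curvature of the central path, which does not give an iteration bound. The closest work is the "anticipated" analysis of Mizuno et al. (1993). It predicts $O(n^{1/4})$ or $O(\log n)$ iterations per bit, depending on the method, by treating a certain subspace as uniformly random at every iteration. Those authors present it as a heuristic.

Our centering step resembles an idea of Chen et al. (2019) for quantile regression. They handle a loss that is unsuitable for Newton's method by fixing a surrogate Hessian and moving the score into a transformed response. Refinement then becomes repeated least squares regression at a shrinking scale. We use this form to write preconditioned gradient descent on the logarithmic barrier. Its score is continued linearly outside a box, a device used for other problems by Bubeck et al. (2018), Axiotis et al. (2020) and Kathuria et al. (2020). The resulting step succeeds whenever every slack changes by at most a constant factor (Proposition 1).

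It remains to bound the length of the central path in the corresponding maximum norm. We derive the exact law of the constraint subspace given a point of the path. Up to one removed and one added direction, this law is invariant under sign changes of the coordinates. This invariance replaces the heuristic assumption and gives an expected length of $O(\log^3n)$ (Theorem 1). The exact optimum is then found in $O(\log^3n)$ expected iterations (Theorem 2). We know of no earlier subpolynomial iteration bound for this model.

### 1.1 Paper Organization and Notations

Section 2 develops the algorithm, Section 3 states its guarantees, and Section 4 lists the questions that remain. All proofs are in Appendix A.

We write $|\cdot|_r$ for the $\ell_r$ norm and $\mathbf 1$ for the vector of ones. Products, quotients and functions of vectors act coordinatewise. The row space of $A$ is $\mathcal R$, and $L=\log n$. The positive constants $C,c$ may vary between occurrences and depend only on the constant $\eta$ of Section 3.

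## 2 Methodology

We first reduce the computation of one central point to least squares. We then link these computations into an algorithm.

### 2.1 Centering by a Pseudo-response

Suppose that $A$ has full row rank and both programs in (1) are strictly feasible. For each $\mu>0$ there is a unique feasible pair $(x(\mu),s(\mu))$ with $x(\mu)s(\mu)=\mu\mathbf 1$, and it depends smoothly on $\mu$ (Ye, 1997, Chapter 2). This curve is the central path. Its dual variable minimizes
$$-\mathbf b^{\rm T}y/\mu-\sum_j\log(\mathbf c_j-a_j^{\rm T}y).$$
We may view this as a regression with responses $\mathbf c_j$, covariates $a_j$ and residuals $s_j$.

Let $\bar s>0$ be a guess for $s(\mu)$, let $K\ge10$, and let $x^0$ be any solution of $Ax^0=\mathbf b$. Define $\psi_K(r)=1/r$ on $[1/K,K]$, and continue it by its tangent lines outside this interval. For a current value $y$, put $r=(\mathbf c-A^{\rm T}y)/\bar s$ and form the pseudo-response
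$$\widetilde Y_j=a_j^{\rm T}y-K^{-2}\bar s_j\{\psi_K(r_j)-\bar s_jx^0_j/\mu\}.$$
The next value is the weighted least squares fit
$$y^+=\arg\min_{y'}\sum_{j=1}^n\bar s_j^{-2}(\widetilde Y_j-a_j^{\rm T}y')^2.\tag{3}$$
The weights stay fixed, and the intermediate iterates need not be feasible.

The procedure $\mathrm{Center}(\bar s,\mu,K)$ starts from the fit of $\mathbf c$ with the same weights and applies (3) $\lceil K^4\log(10K^6\sqrt n)\rceil$ times. It *accepts* if the final $r$ lies in $[2/K,K/2]^n$ and one further update moves $r$ by at most $K^{-5}/10$ in Euclidean norm. Its output is then $\bar sr$.

**Proposition 1.** *(i) If the procedure accepts, its output lies coordinatewise between $0.9\,s(\mu)$ and $1.1\,s(\mu)$.*

*(ii) If $s(\mu)/\bar s\in[3/K,K/3]^n$, the procedure accepts.*

### 2.2 Following the Central Path

Proposition 1 shows that the relevant speed of the path is $|q(\mu)|_\infty$, where
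$$q(\mu)=\frac{{\rm d}\log s(\mu)}{{\rm d}\log\mu}.$$
Differentiating the path equations gives $q\in x\mathcal R$ and $\mathbf 1-q={\rm d}\log x/{\rm d}\log\mu\in(x\mathcal R)^\perp$, where $x\mathcal R=\{x\rho:\rho\in\mathcal R\}$. Hence $q$ is the orthogonal projection of $\mathbf 1$ onto $x\mathcal R$, and
$$|q|_2\le\sqrt n,\qquad|\mathbf 1-q|_2\le\sqrt n.\tag{4}$$
The following algorithm adapts its steps to the actual speed.

**Algorithm 1** (Path following by pseudo-responses).

*Input:* $A,\mathbf b,\mathbf c$ and $\eta$. Put $\mu_1=\eta^3/2$ and $N=\lceil2\sqrt n\rceil$.

1. Run $\mathrm{Center}(\mathbf 1,\mu_1,K)$ for $K=10,20,40,\dots$ until it accepts. Let $\bar s$ be its output and set $\bar\mu=\mu_1$.
2. Take the indices of the $m$ smallest entries of $\bar s$ as a basis. If this basis is primal and dual feasible, return its solution.
3. Call $i\in\{1,\dots,N\}$ *good* if $\mathrm{Center}(\bar s,\bar\mu e^{-i/N},10)$ accepts. If $N$ is good, take $i=N$. Otherwise use bisection to find a good $i$ such that $i+1$ is not good.
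4. Replace $\bar s$ by the corresponding output and $\bar\mu$ by $\bar\mu e^{-i/N}$. Go to Step 2.

We show in Appendix A.3 that $i=1$ is always good, so the bisection is well defined. An *iteration* is one pass through Steps 2–4. It requires two $m\times m$ matrix inversions and $O(\log^2n)$ fits (3), all with the same weights.

## 3 Theoretical Results

Fix $\eta\in(0,1/2]$. We assume that $n$ is sufficiently large in terms of $\eta$, and impose the following conditions on (2).

(C1) The entries of $A$ are independent and standard normal.

(C2) The dimensions satisfy $\eta n\le m\le(1-\eta)n$.

(C3) The vectors $\hat x,\hat s\in[\eta,1/\eta]^n$ and $\hat y\in\mathbb R^m$ are deterministic and otherwise arbitrary.

Condition (C1) makes $\mathcal R$ a uniformly distributed subspace. Under (C2), replacing $n$ by the rank does not improve the worst-case bounds. Condition (C3) includes the classical case $\hat x=\hat s=\mathbf 1$, and covers bounded random vectors independent of $A$ by conditioning.

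Our first theorem describes the central path and does not involve the algorithm.

**Theorem 1.** *Under (C1)–(C3),*
$$\mathbb E\int_{n^{-8}}^{\mu_1}|q(\mu)|_\infty\frac{{\rm d}\mu}{\mu}\le C\log^3n.$$
*Moreover, $|x(\mu_1)+s(\mu_1)|_\infty\le C\sqrt{\log n}$ with probability at least $1-Cn^{-5}$.*

The deterministic bound (4) gives only $O(\sqrt n\log n)$ for this integral. Combining Theorem 1 with Proposition 1 yields our main result.

**Theorem 2.** *Under (C1)–(C3), Algorithm 1 returns the exact optimal solution of (1) almost surely. Its expected number of iterations is $O(\log^3n)$, and its expected total number of least squares fits is $O(\log^5n)$.*

**Remark 1.** In the real arithmetic model, a matrix can be inverted in parallel time $O(\log^2n)$ with polynomially many processors (Csanky, 1976). A matrix–vector product takes parallel time $O(\log n)$. Algorithm 1 therefore has expected parallel time $O(\log^6n)$. By contrast, linear programming is P-hard in the worst case (Dobkin et al., 1979).

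**Remark 2.** The curvature integral of Sonnevend et al. (1991) is $\int|q(\mathbf 1-q)|_2^{1/2}{\rm d}\mu/\mu$. Its integrand is at most $n^{1/4}(1+|q|_\infty)$. Over the range in Theorem 1, its expectation is thus $O(n^{1/4}\log^3n)$. This agrees with the exponent $1/4$ anticipated by Mizuno et al. (1993).

## 4 Conclusions and Future Directions

We have proved that a path-following method solves Todd's random LP exactly in polylogarithmically many iterations. The pseudo-response reduces the problem to the speed of individual slacks, and a hidden sign symmetry shows that this speed is small.

The result concerns Algorithm 1, and does not bound the iteration count of the predictor–corrector methods in standard software. We do not know whether the exponent $3$ is sharp. The proof also uses rotation invariance, proportional dimensions and bounded planted points. Removing these restrictions would be of interest, as would an analogous bound for the quantile regression program studied by Portnoy and Koenker (1997).

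## Appendix A: Proof of Results

### A.1 Proof of Proposition 1

The vector $r$ ranges over an affine space $\mathcal A$ parallel to $\mathcal R/\bar s$. Let $\Pi$ be the orthogonal projection onto $\mathcal R/\bar s$. The update (3) reads
$$r^+=r+K^{-2}F(r),\qquad F(r)=\Pi\{\psi_K(r)-\bar sx^0/\mu\}.$$
For $r,r'\in\mathcal A$, we have $F(r)-F(r')=-\Pi E(r-r')$, where $E$ is diagonal with entries in $[K^{-2},K^2]$. The update is therefore a contraction of $\mathcal A$ with factor $1-K^{-4}$. Its fixed point $r^*$ satisfies
$$K^{-2}|r-r^*|_2\le|F(r)|_2\le K^2|r-r^*|_2.\tag{5}$$
For $r\in\mathcal A\cap[1/K,K]^n$, the equation $F(r)=0$ says that $A\{\mu/(\bar sr)\}=\mathbf b$. Equivalently, $\bar sr=s(\mu)$.

If the procedure accepts, then $|F(r)|_2\le K^{-3}/10$, so (5) gives $|r-r^*|_2\le1/(10K)$. Hence $r^*\in[1.9/K,K]^n$ and $r^*=s(\mu)/\bar s$. Part (i) follows.

Under the hypothesis of (ii), again $r^*=s(\mu)/\bar s$. The starting point is the element of $\mathcal A$ of least norm, so it lies within $|r^*|_2\le K\sqrt n$ of $r^*$. After the prescribed number of updates, the distance is at most $K^{-5}/10$. Both acceptance tests then hold, by (5). ∎

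### A.2 Proof of Some Technical Lemmas

The vectors $x$ and $s$ do not depend on $\hat y$, so we take $\hat y=0$. Put
$$u=x-\hat x,\qquad v=s-\hat s,\qquad\kappa=\hat x^{\rm T}\hat s/n.$$
Note that $\mu_1\le\kappa/4$. On the path, $u\in\mathcal R^\perp$ and $v\in\mathcal R$. Thus $u^{\rm T}v=0$, that is,
$$\hat s^{\rm T}x+\hat x^{\rm T}s=n(\kappa+\mu).\tag{6}$$
Write $x=\sqrt\mu\,\lambda$, $s=\sqrt\mu/\lambda$ and $\Lambda={\rm diag}(\lambda)$. Then (6) becomes
$$h(\mu):=\sqrt\mu+\frac\kappa{\sqrt\mu}=\frac1n\sum_j\Big(\hat s_j\lambda_j+\frac{\hat x_j}{\lambda_j}\Big).\tag{7}$$
The function $h$ decreases on $(0,\kappa)$. Let $\mathcal D$ be the set of $\lambda\in(0,\infty)^n$ for which (7) has a root $\mu\in(0,\kappa)$. On $\mathcal D$, we regard $\mu,x,s,u,v$ as deterministic functions of $\lambda$. We also define
$$z=\hat xs-\mu\mathbf 1=-\sqrt\mu\,\Lambda^{-1}u,\qquad w=\hat s x-\mu\mathbf 1=-\sqrt\mu\,\Lambda v,$$
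so that $z^{\rm T}w=0$.

Let $I=[n^{-8},\mu_1]$. Let $\mathcal G$ consist of the $\lambda\in\mathcal D$ with
$$\mu\in I,\qquad |u|_1,|v|_1\ge c_1n,\qquad|u|_2,|v|_2\le C_1\sqrt n.$$
Let $\mathcal E\subset\mathcal G$ be the subset on which $|x+s|_\infty\le C_2\sqrt L$. The constants $c_1,C_1$ are fixed in Lemma 1, and $C_2$ in Lemma 4.

**Lemma 1.** *With probability at least $1-Ce^{-c\sqrt n}$, we have $\lambda(\mu)\in\mathcal G$ for all $\mu\in I$.*

*Proof.* We use Kashin's theorem (Pisier, 1989, Chapter 6). With probability at least $1-e^{-cn}$, every vector $\rho$ in a uniformly random subspace of dimension at most $(1-\eta)n$ satisfies $|\rho|_2\le C|\rho|_1/\sqrt n$. Apply this to $\mathcal R$ and $\mathcal R^\perp$. By (6), $|u|_1+|v|_1\le Cn$, and therefore $|u|_2,|v|_2\le C\sqrt n$.

For the lower bounds, let $f$ be the projection of $\hat s$ onto $\mathcal R^\perp$. Then
$$f=\beta\hat s+\sqrt{\beta(1-\beta)}\,|\hat s|_2\,\theta,$$
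where $\beta\sim{\rm Beta}((n-m)/2,m/2)$ and $\theta$ is uniform on the unit sphere of $\hat s^\perp$. We have $\mathbb E|\theta|_4^4\le C/n$, and $|\cdot|_4$ is 1-Lipschitz. By concentration on the sphere, with probability at least $1-Ce^{-c\sqrt n}$,
$$|f|_2^2\ge\eta^3n/2,\qquad|f|_4\le Cn^{1/4}.$$
Put $z'=s-\mu/\hat x$. Since $f\perp v$ and $\mu\le\mu_1$,
$$f^{\rm T}z'\ge|f|_2^2-\mu\sqrt n\,|f|_2/\eta\ge|f|_2^2/2\ge cn.$$
Hölder's inequality gives $f^{\rm T}z'\le|f|_4|z'|_1^{1/2}|z'|_2^{1/2}$. As $|z'|_2\le C\sqrt n$, we obtain $|z'|_1\ge cn$.

Now $z'=-su/\hat x$, so $|z'|_1\le C|s|_2|u|_2$. Hence $|u|_2\ge c\sqrt n$, and Kashin's inequality gives $|u|_1\ge cn$. Exchanging the primal and dual roles proves the bound for $v$. ∎

We next compute the law of $\mathcal R$ given a point of the path. Let $G_0$ be an auxiliary $m\times n$ standard Gaussian matrix, and set
$$H=G_0\Lambda^2G_0^{\rm T},\qquad P=\Lambda G_0^{\rm T}H^{-1}G_0\Lambda,\qquad Q={\rm Id}-P,$$
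$$g_1=z^{\rm T}Pz,\qquad g_2=w^{\rm T}Qw,\qquad g_0=z^{\rm T}Pw,\qquad\Delta=g_1g_2+g_0^2.$$
Define the subspace and the weight
$$\mathcal V=({\rm range}\,P\cap z^\perp)+{\rm span}(w),\qquad W(\lambda)=\frac{\mu^{n/2-2}}{(\kappa-\mu)\,|u|_2^{m+1}\,|v|_2^{n-m+1}}.$$

**Lemma 2.** *There is a number $c_{m,n}>0$ such that every measurable $\Phi\ge0$ satisfies*
$$\mathbb E\int_0^\kappa\Phi\big(\lambda(\mu),\Lambda(\mu)\mathcal R\big)\frac{{\rm d}\mu}\mu=\big\langle\Delta\,\Phi(\lambda,\mathcal V)\big\rangle,$$
*where*
$$\langle\Psi\rangle:=c_{m,n}\int_{\mathcal D}W(\lambda)\,\mathbb E_{G_0}[\Psi\det H]\prod_j\frac{{\rm d}\lambda_j}{\lambda_j^2}.$$

*Proof.* This is a Kac–Rice computation (see Azaïs and Wschebor, 2009). For a smooth map $F$ whose derivative is onto at its zeros, let $\delta(F)$ denote the Leray measure on $\{F=0\}$. By the coarea formula, it obeys the usual change of variables rule in the ambient space. It can be evaluated by solving $F=0$ for any set of variables with nonsingular Jacobian, and dividing by the absolute value of that Jacobian. Below, $\propto$ hides factors depending only on $m$ and $n$.

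Take $F(A,y,\mu)=A(\mu/s-\hat x)=Au$, with $s=\hat s-A^{\rm T}y>0$. For almost every $A$, it has exactly one zero in $y$, and $\partial_yF=A\Lambda^2A^{\rm T}$. For fixed $\mu<\kappa$, both $u$ and $v$ are almost surely nonzero at this zero. Otherwise a fixed nonzero vector would lie in $\mathcal R$ or in $\mathcal R^\perp$. The left side of the lemma is therefore proportional to
$$\int\Phi\,e^{-{\rm tr}(AA^{\rm T})/2}\det(A\Lambda^2A^{\rm T})\,\delta(Au)\,{\rm d}A\,{\rm d}y\,\frac{{\rm d}\mu}\mu.$$

Use polar coordinates for $y$, and rotate the rows of $A$ so that $y=(-t,0,\dots,0)^{\rm T}$. This contributes $t^{m-1}{\rm d}t$. The first row of $A$ is now $v^{\rm T}/t$. Let $G$ contain the other rows, and let $M$ be the matrix with rows $v^{\rm T}$ and $G$. Replacing the first row by the variable $s$ contributes $t^{-n}$ from the volume element, $t$ from the first constraint, and $t^{-2}$ from the determinant. The integral over $t$ is
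$$\int_0^\infty t^{m-n-2}e^{-|v|_2^2/(2t^2)}{\rm d}t\propto|v|_2^{-(n-m+1)}.$$
The constraint $Gu=0$ contributes $|u|_2^{-(m-1)}$, and makes the rows of $G$ independent standard Gaussian vectors in $u^\perp$.

Now substitute $s=\sqrt\mu/\lambda$, so that ${\rm d}s=\mu^{n/2}\prod_j\lambda_j^{-2}{\rm d}\lambda_j$. Solve the remaining constraint $u^{\rm T}v=0$ for $\mu$. At the root, $\mu\,\partial_\mu(u^{\rm T}v)=-n(\kappa-\mu)/2$. We arrive at a multiple of
$$\int_{\mathcal D}\frac{\mu^{n/2}\,\mathbb E_G[\Phi\det(M\Lambda^2M^{\rm T})]}{(\kappa-\mu)|u|_2^{m-1}|v|_2^{n-m+1}}\prod_j\frac{{\rm d}\lambda_j}{\lambda_j^2},\tag{8}$$
where $\Phi$ is evaluated at $\lambda$ and the row space of $M\Lambda$.

To construct $G$ from $G_0$, put $\gamma=G_0u$. Rotate the rows of $G_0$, by a rotation depending only on $\gamma$, so that $\gamma$ points along the last axis. Let $G$ be the first $m-1$ rows. This matrix has the required law and is independent of $\gamma$. The row space of $G\Lambda$ is ${\rm range}\,P\cap z^\perp$, so that of $M\Lambda$ is $\mathcal V$. The cofactor formula gives
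$$|\gamma|_2^2\det(G\Lambda^2G^{\rm T})=(\gamma^{\rm T}H^{-1}\gamma)\det H=(g_1/\mu)\det H.$$
Adding the row $\Lambda v$ multiplies the Gram determinant by its squared distance from the other rows, which is $(g_2+g_0^2/g_1)/\mu$. Thus
$$|\gamma|_2^2\det(M\Lambda^2M^{\rm T})=\mu^{-2}\Delta\det H.$$
Since $\gamma$ is independent of $G$ and $\mathbb E|\gamma|_2^2=m|u|_2^2$, formula (8) proves the lemma. ∎

Given $P$, draw an $m$-element subset $B\subset\{1,\dots,n\}$ with probability $\det P_{B\times B}$, and write $\mathbb E_B$ for its expectation. This is a determinantal measure (Lyons, 2003), so for $j\ne l$,
$$\mathbb P(j\in B)=P_{jj},\qquad\mathbb P(j,l\in B)=P_{jj}P_{ll}-P_{jl}^2.\tag{9}$$
The same formulas hold for $B^c$ with $Q$ in place of $P$.

Put $\zeta_j=z_j$ for $j\in B$ and $\zeta_j=w_j$ for $j\notin B$. Define
$$S_0=\sum_{j\in B,\,l\notin B}\zeta_j^2\zeta_l^2,\qquad S_1=\sum_{j\in B,\,l\notin B}\big(|\zeta_j|\zeta_l^2+\zeta_j^2|\zeta_l|\big),$$
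$$S_2=\sum_{j\ne k\in B}|\zeta_j\zeta_k|+\sum_{l\ne k\in B^c}|\zeta_l\zeta_k|.$$

Changing the signs of columns of $G_0$ preserves its law and $\det H$. Inside $\langle\cdot\rangle$, we may therefore replace $P$ by $\Sigma P\Sigma$ and average over $\Sigma$, a diagonal matrix of independent uniform signs $\sigma_j$. This replacement does not change the law of $B$. In the next lemma, $\Delta$ is computed from $\Sigma P\Sigma$, and $q$ is the projection of $\mathbf 1$ onto the corresponding $\mathcal V$.

**Lemma 3.** *Let $\bar\Delta=\mathbb E_\sigma\Delta$. For every $\lambda\in\mathcal D$, we have $\bar\Delta\ge\mathbb E_BS_0$. For $\lambda\in\mathcal E$,*
$$\mathbb E_\sigma\big[\Delta|q|_\infty\big]\le C\big(L^2\bar\Delta+L\,\mathbb E_BS_1+\mathbb E_BS_2\big).$$

*Proof.* Set
$$T_z=\sum_jP_{jj}z_j^2,\quad T_w=\sum_jQ_{jj}w_j^2,\quad N_z=\sum_jP_{jj}|z_j|,\quad N_w=\sum_jQ_{jj}|w_j|.$$
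Expanding the quadratic forms in the signs gives
$$\bar\Delta=T_zT_w+\Big(\sum_jP_{jj}z_jw_j\Big)^2+\frac12\sum_{j\ne l}P_{jl}^2(z_jw_l-z_lw_j)^2.$$
By (9), the right side also equals $\mathbb E_BS_0+\mathbb E_B(\sum_{j\in B}z_jw_j)^2$. This proves the first assertion and shows that $T_zT_w\le\bar\Delta$.

Write $P_\sigma=\Sigma P\Sigma$ and $Q_\sigma={\rm Id}-P_\sigma$, and suppose $\Delta>0$. Since $z\perp w$,
$$\mathcal V^\perp=({\rm range}\,Q_\sigma+{\rm span}(z))\cap w^\perp.$$
As $q\in\mathcal V$ and $\mathbf 1-q\in\mathcal V^\perp$, there are scalars $\alpha,\beta$ with
$$q=P_\sigma\mathbf 1-\alpha P_\sigma z+\beta Q_\sigma w.$$
Put $f_1=z^{\rm T}P_\sigma\mathbf 1$ and $f_2=w^{\rm T}Q_\sigma\mathbf 1$. The relations $z^{\rm T}q=0$ and $w^{\rm T}(\mathbf 1-q)=0$ read $\alpha g_1+\beta g_0=f_1$ and $-\alpha g_0+\beta g_2=f_2$. Solving them yields
$$\Delta q=\Delta P_\sigma\mathbf 1-(g_2f_1-g_0f_2)P_\sigma z+(g_1f_2+g_0f_1)Q_\sigma w.\tag{10}$$

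Let $\|\cdot\|_r$ be the $L^r$ norm over the signs. For a polynomial $f$ of degree at most four, Bonami's inequality gives $\|f\|_4\le9\|f\|_2$ (O'Donnell, 2014, Chapter 9). By interpolation, $\|f\|_2\le81\|f\|_1$. Since $\Delta,g_1,g_2$ are nonnegative,
$$\|\Delta\|_2\le C\bar\Delta,\quad\|g_1\|_4\le CT_z,\quad\|g_2\|_4\le CT_w,\quad\|g_0\|_4\le C\bar\Delta^{1/2}.$$
Computing means and variances, with $\sum_lP_{jl}^2=P_{jj}$, gives
$$\|f_1\|_2\le N_z+\sqrt{2T_z},\qquad\|f_2\|_2\le N_w+\sqrt{2T_w}.$$

For a fixed vector $\rho$, the absolute value of $(P_\sigma\rho)_i$ is that of a Rademacher sum with variance $\sum_jP_{ij}^2\rho_j^2\le|\rho|_\infty^2$. The subgaussian maximal inequality gives
$$\big\|\,|P_\sigma\rho|_\infty\big\|_4\le C\sqrt L\,|\rho|_\infty.$$
The first term of (10) therefore contributes at most $C\sqrt L\,\bar\Delta$.

On $\mathcal E$ we have $|z|_\infty\le C\sqrt L$, and always $|P_\sigma z|_\infty\le\sqrt{g_1}$. By Hölder's inequality, the second term of (10) contributes at most
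$$C\Big\{T_w\big(N_z+\sqrt{T_z}\big)+\bar\Delta^{1/2}\big(N_w+\sqrt{T_w}\big)\Big\}\min\big(L,\sqrt{T_z}\big).\tag{11}$$
By (9), $P_{jj}Q_{ll}\le\mathbb P(j\in B,l\notin B)$ for $j\ne l$. Separating the diagonal terms, we get
$$T_wN_z\le\mathbb E_BS_1+T_w\sqrt{T_z}.$$
Similarly,
$$N_w^2\le\mathbb E_BS_2+\sum_{j,l}Q_{jl}^2|w_jw_l|\le\mathbb E_BS_2+T_w.$$
Insert these bounds in (11). Use the factor $L$ on the terms containing $S_1$ or $S_2$, and the factor $\sqrt{T_z}$ on the others. The result is at most
$$C\big\{L\,\mathbb E_BS_1+L(\bar\Delta\,\mathbb E_BS_2)^{1/2}+\bar\Delta\big\},$$
which has the required form. The third term of (10) is symmetric to the second. ∎

Let $G_{0,B}$ consist of the columns of $G_0$ indexed by $B$. We have
$$\det H\,\det P_{B\times B}=(\det G_{0,B})^2\prod_{j\in B}\lambda_j^2,\qquad\mathbb E(\det G_{0,B})^2=m!.$$
Consequently, for any nonnegative function $S$ of $(B,\lambda)$,
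$$\langle\mathbb E_BS\rangle=\sum_B\int S\,{\rm d}\nu_B,\qquad{\rm d}\nu_B=c_{m,n}\,m!\,W(\lambda)\prod_{j\in B}{\rm d}\lambda_j\prod_{j\notin B}\frac{{\rm d}\lambda_j}{\lambda_j^2}.\tag{12}$$
Put $I'=[n^{-8}/2,2\mu_1]$. Lemma 2 with $\Phi=1\{\mu\in I'\}$ and the first part of Lemma 3 give
$$\sum_B\int_{\mu\in I'}S_0\,{\rm d}\nu_B\le\big\langle\Delta\,1\{\mu\in I'\}\big\rangle=\int_{I'}\frac{{\rm d}\mu}\mu\le CL.\tag{13}$$
We compare all remaining integrals with (13), so the value of $c_{m,n}$ is never needed.

**Lemma 4.** *If $C_2$ is large enough, then*
$$\sum_B\int_{\mathcal G}S_1\,{\rm d}\nu_B\le CL^2,\qquad\sum_B\int_{\mathcal G}S_2\,{\rm d}\nu_B\le CL^3,\qquad\sum_B\nu_B(\mathcal G\setminus\mathcal E)\le Cn^{-8}.$$

*Proof.* Fix $B$ and a set $J=\{j,l,k\}$ of three distinct indices, with $j\in B$ and $l\notin B$. Fix the coordinates of $\lambda$ outside $J$, and suppose that the resulting three-dimensional fiber meets $\mathcal G$. We first describe $W$ on this fiber, then integrate over it.

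*Step 1: a reference point.* Define $\mu_0$ by (7), with the indices in $J$ omitted from the sum. At a point of $\mathcal G$, all $x_i$ and $s_i$ are at most $C\sqrt n$. The omitted terms therefore change the right side of (7) by at most $C/\sqrt{n\mu}$. Also,
$$-\frac{{\rm d}h}{{\rm d}\log\mu}=\frac{\kappa-\mu}{2\sqrt\mu}\ge\frac\kappa{4\sqrt\mu}\qquad(\mu\le\kappa/2).\tag{14}$$
Hence $\mu_0$ exists and $1\le\mu_0/\mu\le1+C/\sqrt n$ at that point. In particular, $n^{-8}\le\mu_0\le2\mu_1$.

Set
$$u^0=(\sqrt{\mu_0}\lambda_i-\hat x_i)_{i\notin J},\qquad v^0=(\sqrt{\mu_0}/\lambda_i-\hat s_i)_{i\notin J}.$$
Deleting three coordinates and replacing $\mu$ by $\mu_0$ changes $|u|_1$ and $|v|_1$ by $O(\sqrt n)$. The definition of $\mathcal G$ then gives
$$cn\le|u^0|_2^2,\ |v^0|_2^2\le Cn.$$
Let $W_0$ be the expression for $W$ evaluated at $\mu_0,u^0,v^0$. It is constant on the fiber.

*Step 2: the weight on the fiber.* For $i\in J$, put $\rho_i=\sqrt{\mu_0}\lambda_i$ if $i\in B$, and $\rho_i=\sqrt{\mu_0}/\lambda_i$ otherwise. On the fiber, $\nu_B$ is a constant multiple of $W\prod_{i\in J}{\rm d}\rho_i$. Let
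$$\xi_i=\rho_i+\mu_0/\rho_i,\qquad\xi=\sum_{i\in J}\xi_i.$$
Consider any point of the fiber with $\xi\le C\sqrt n$. This includes all its points in $\mathcal G$. Such a point belongs to $\mathcal D$, and (7) and (14) give
$$0\le\log(\mu_0/\mu)\le C\xi/n.$$
Thus $\mu\in I'$, and
$$|u|_2^2=|u^0|_2^2+\sum_{i\in J}x_i^2+O(1+\xi),\qquad|v|_2^2=|v^0|_2^2+\sum_{i\in J}s_i^2+O(1+\xi).$$
The quantity $\sum_{i\in J}(x_i^2+s_i^2)$ is comparable to $\xi^2$ and is at most $Cn$. By (C2), both norm exponents in $W$ are comparable to $n$. The logarithm of the remaining factor $\mu^{n/2-2}/(\kappa-\mu)$ changes by $O(\xi)$. Taking logarithms therefore gives
$$c\,e^{-C\xi^2}\le W/W_0\le C\prod_{i\in J}e^{-c\xi_i^2}.\tag{15}$$

*Step 3: integration over the fiber.* For $i\in J$, the number $\zeta_i+\mu$ equals $\sqrt{\mu\mu_0}/\rho_i$ times either $\hat x_i$ or $\hat s_i$. So $|\zeta_i|\le C\mu_0(1+1/\rho_i)$. Split the range of $\rho_i$ at $\mu_0$ and $1$, and substitute $\mu_0/\rho_i$ on the first part. This gives
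$$\int_0^\infty\{\mu_0(1+1/\rho_i)\}^r e^{-c\xi_i^2}\,{\rm d}\rho_i\le\begin{cases}C,&r=0,\\C\mu_0L,&r=1,\\C\mu_0,&r=2.\end{cases}\tag{16}$$

For a lower bound, take $\rho_j,\rho_l\in[\eta\mu_0/8,\eta\mu_0/4]$ and $\rho_k\in[1,2]$. On this box, $\xi\le C$ and $\zeta_j,\zeta_l\ge1$. By (15), the integral of $\zeta_j^2\zeta_l^2W$ over the box is at least $cW_0\mu_0^2$.

Write $\mathcal I_{jl}=\int_{\mu\in I'}\zeta_j^2\zeta_l^2\,{\rm d}\nu_B$. Compare the last lower bound with (15) and (16), and integrate over the fibers. We obtain
$$\int_{\mathcal G}\big(|\zeta_j|\zeta_l^2+\zeta_j^2|\zeta_l|\big){\rm d}\nu_B\le CL\,\mathcal I_{jl},\qquad\int_{\mathcal G}\big(|\zeta_j\zeta_k|+|\zeta_l\zeta_k|\big){\rm d}\nu_B\le CL^2\,\mathcal I_{jl}.$$
Since $x_k+s_k\le\xi_k$ and $\mu_0\ge n^{-8}$, the same comparison gives
$$\nu_B\big(\mathcal G\cap\{x_k+s_k>C_2\sqrt L\}\big)\le Cn^{16-cC_2^2}\,\mathcal I_{jl},$$
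with $c$ and $C$ independent of $C_2$.

Finally, sum over the indices appearing in each integrand, and average over the indices of $J$ that do not appear. Both $B$ and $B^c$ have size comparable to $n$. The three sums for a given $B$ are therefore at most $\sum_{j\in B,l\notin B}\mathcal I_{jl}$ times $CL$, $CL^2$ and $Cn^{17-cC_2^2}$, respectively. Summing over $B$ and applying (13) finishes the proof. ∎

The last lemma controls termination. It is an anti-concentration argument in the spirit of Spielman and Teng (2003).

**Lemma 5.** *Almost surely, (1) has a unique optimal pair $(x^*,s^*)$. Exactly $m$ coordinates of $x^*$ are positive, and $s^*$ is positive on the others. The gap $\Gamma=\min_j(x^*_j+s^*_j)$ satisfies $\mathbb P(\Gamma\le\varepsilon)\le Cn^{3/2}\varepsilon$ for all $\varepsilon>0$.*

*Proof.* Almost surely, every $m\times m$ submatrix $A_B$ is invertible. The basic solutions are
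$$x_B=\hat x_B+A_B^{-1}A_{B^c}\hat x_{B^c},\qquad s_{B^c}=\hat s_{B^c}-A_{B^c}^{\rm T}A_B^{-\rm T}\hat s_B.$$
Each coordinate is a nonzero rational function of $A$, and is therefore almost surely nonzero. This proves the first assertions.

Fix $j$ and write $a_j=R\theta$ with $|\theta|_2=1$. Condition on $\theta$ and the other columns. Replace $x_j,\hat x_j$ by $Rx_j,R\hat x_j$, and $s_j,\hat s_j$ by $s_j/R,\hat s_j/R$. In these variables, the constraint matrix does not depend on $R$.

Compare the optimal pairs at two values $R_1<R_2$, and let brackets denote the increment from $R_1$ to $R_2$. The increments of the rescaled $u$ and $v$ are orthogonal. For $l\ne j$, complementarity gives $[x^*_l][s^*_l]\le0$. Hence
$$\big([Rx^*_j]-\hat x_j[R]\big)\big([s^*_j/R]-\hat s_j[1/R]\big)\ge0.$$
If $0<x_j^*\le\varepsilon$ at both values, the second factor is positive, so $\varepsilon R_2\ge\hat x_j(R_2-R_1)$. If $0<s_j^*\le\varepsilon$ at both values, the first factor is negative, so $\varepsilon/R_1\ge\hat s_j(1/R_1-1/R_2)$. In either case, $R_1/R_2\ge1-\varepsilon/\eta$.

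For $\varepsilon\le\eta/2$, each of the two events thus confines $\log R$ to an interval of length $2\varepsilon/\eta$, up to a null set. Since $R^2$ is $\chi_m^2$, the density of $\log R$ is at most $C\sqrt m$. A union bound over $j$ proves the claim, which is trivial for larger $\varepsilon$. ∎

### A.3 Proof of Theorem 1 and Theorem 2

*Proof of Theorem 1.* On $\mathcal G$, we have $\Delta\le2|z|_2^2|w|_2^2\le Cn^2$. Lemmas 1, 2 and 4, together with (12), give
$$\mathbb E\int_I1\{\lambda(\mu)\notin\mathcal E\}\frac{{\rm d}\mu}\mu\le CLe^{-c\sqrt n}+Cn^2\sum_B\nu_B(\mathcal G\setminus\mathcal E)\le Cn^{-6}.\tag{17}$$
By (4), this part of the path contributes $O(n^{-11/2})$ to the expected length.

The vector $q(\mu)$ is the projection of $\mathbf 1$ onto $\Lambda(\mu)\mathcal R$. By Lemmas 2 and 3 and (12), the remaining part contributes
$$\big\langle1_{\mathcal E}\Delta|q|_\infty\big\rangle\le CL^2\langle1_{\mathcal E}\Delta\rangle+CL\sum_B\int_{\mathcal G}S_1\,{\rm d}\nu_B+C\sum_B\int_{\mathcal G}S_2\,{\rm d}\nu_B.$$
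Each term is at most $CL^3$, by (13) and Lemma 4. This proves the first assertion.

Suppose next that $|x(\mu_1)+s(\mu_1)|_\infty>eC_2\sqrt L$. By (4), $\lambda(\mu)\notin\mathcal E$ for every $\mu\in[\mu_1e^{-1/\sqrt n},\mu_1]$. Markov's inequality and (17) bound the probability of this event by $Cn^{-11/2}$. ∎

*Proof of Theorem 2.* We treat the initialization, the progress per iteration and the termination in turn.

Since $s(\mu_1)=\mu_1/x(\mu_1)$, Proposition 1 shows that Step 1 accepts once $K\ge C|x(\mu_1)+s(\mu_1)|_\infty$. By Theorem 1, $K=O(\sqrt L)$ suffices with probability at least $1-Cn^{-5}$. By (6), $K=O(n)$ always suffices. Step 1 therefore uses $O(L^3)$ fits in expectation.

From then on, Proposition 1(i) maintains $\bar s/s(\bar\mu)\in[0.9,1.1]^n$. Define the length
$$\ell(\mu,\bar\mu)=\int_\mu^{\bar\mu}|q(t)|_\infty\,\frac{{\rm d}t}t.$$
If $\ell(\mu,\bar\mu)\le1$, then
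$$s(\mu)/\bar s\in[1/(1.1e),\,e/0.9]^n\subset[3/10,\,10/3]^n,$$
so $\mathrm{Center}(\bar s,\mu,10)$ accepts. By (4), a step of size $1/N$ in $\log\mu$ has length at most $1/2$. In particular, $i=1$ is good. If $i+1$ is not good, the step for $i+1$ has length greater than $1$, so the step for $i$ has length at least $1/2$. Every iteration that reaches Step 4 thus either decreases $\log\bar\mu$ by $1$ or covers length at least $1/2$.

Orthogonality of $x-x^*$ and $s-s^*$ gives $x^{\rm T}s^*+s^{\rm T}x^*=n\mu$. If $x_j^*>0$, it follows that $s_j\le n\mu/\Gamma$. If $s_j^*>0$, it follows that $s_j=\mu/x_j\ge\Gamma/n$. Step 2 therefore selects the optimal basis as soon as
$$\bar\mu\le\mu_*:=\min\{\Gamma^2/(4n^2),\,n^{-8}\}.$$
Any earlier return is also optimal, because a primal and dual feasible basis is optimal.

The number of iterations is consequently at most
$$2+\log(1/\mu_*)+2\ell(\mu_*,\mu_1)\le2+8L+2\ell(n^{-8},\mu_1)+(1+2\sqrt n)\log(n^{-8}/\mu_*).$$
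By Lemma 5,
$$\mathbb E\log(n^{-8}/\mu_*)\le\int_0^\infty\mathbb P\big(\Gamma\le2n^{-3}e^{-r/2}\big)\,{\rm d}r\le Cn^{-3/2}.$$
Theorem 1 now bounds the expected number of iterations by $CL^3$. Each iteration makes $O(L)$ calls to $\mathrm{Center}$, and each call uses $O(L)$ fits. The expected total number of fits is $O(L^5)$. ∎
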